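\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Extended states on hyperbolic lattices]{Extended states on the square tilings of the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model on the tiling of the hyperbolic plane by squares, with any number $q\geq5$ of squares at each vertex. If the potential has a small second moment, we show that the spectrum is almost surely purely absolutely continuous on intervals near both edges of the unperturbed spectrum. The proof compares the operator-valued Cauchy transform of a disordered half-plane with that of a clean one, uniformly up to the real axis.
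\end{abstract}

\maketitle

\section{Introduction}

The Anderson model on a graph is the operator $H=A+V$, where $A$ is the adjacency operator and $V$ is multiplication by independent and identically distributed real random variables. A basic question is whether extended states, that is, absolutely continuous spectrum, survive weak disorder. For regular trees of degree at least three, Klein \cite{Klein} proved that they do. Other proofs were given in \cite{ASW,FHS}, and much more is now known about this case \cite{AW,AL}. Klein's theorem was extended to trees of finite cone type \cite{KLW} and, in the works closest to ours, to products of a tree with a finite graph \cite{FHH,KS}.

All these graphs fall into independent parts when boundedly many edges are removed, so that the resolvent obeys a recursion for matrices of a fixed size. A tiling of the hyperbolic plane has only one end and admits no such cuts. Hyperbolic lattices have been realized in experiments \cite{KFH}, and numerical work predicts an Anderson transition on them \cite{CMB}. To our knowledge, absolutely continuous spectrum in the presence of disorder has not been established for any of them. We establish it here for all regular tilings by squares.

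We take the general scheme from the operator-valued Berry-Esseen theorem of Mai and Speicher \cite{MS}. They lift a scalar problem to an operator-valued Cauchy transform, use resolvent identities to show that this transform solves the fixed point equation of the limiting model up to an error, and then compare the two solutions. In \cite{MS} the coefficients are matrices, the spectral parameter is large, and the error is small because there are many summands. Here the coefficients are operators along an infinite geodesic and the spectral parameter tends to the spectrum. The main new step is therefore a bound on the error which depends neither on a dimension nor on the distance to the real axis. We obtain it by moving a small fraction of the error from one family of half-planes to an independent family. The gain is linear in that fraction, while the cost is quadratic.

Fix $q\geq5$. Let $W$ be the vertex set of the regular tiling $\{4,q\}$ of the hyperbolic plane, in which $q$ squares meet at each vertex, and put $\rho:=\|A\|$. A geodesic through the midpoints of opposite edges of a square cuts $W$ into two \emph{half-planes}. The boundary of a half-plane $U$ is a path isometric to $\Z$; we write $J:\ell^2(\Z)\to\ell^2(U)$ for its inclusion. Let $A_U$ and $H_U$ be the compressions of $A$ and $H$ to $\ell^2(U)$. The operator-valued Cauchy transforms of the clean and the disordered half-plane are
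$$\gamma(z):=J^*(z-A_U)^{-1}J\qquad\text{and}\qquad\Gamma(z):=J^*(z-H_U)^{-1}J.$$
We denote the common second moment of the variables $V(x)$ by $\lambda^2$.

\begin{theorem}\label{thm:operator}
For every $q\geq5$ there is $\delta>0$ with the following property. For each compact interval $I\subset(\rho-\delta,\rho)$ there are $\lambda_0,\eta_0,C>0$ such that, if $V$ is bounded and $\lambda\leq\lambda_0$, then
$$\|\E\Gamma-\gamma\|\leq C\lambda\qquad\text{and}\qquad\big\|\E\big[(\Gamma-\gamma)^*(-\Im\Gamma)^{-1}(\Gamma-\gamma)\big]\big\|\leq C\lambda^2$$
at all $z\in I+i(0,\eta_0]$. The constants depend only on $q$ and $I$.
\end{theorem}

Passing from half-planes to the whole lattice gives our main result. It requires neither boundedness nor any regularity of the distribution of the potential.

\begin{theorem}\label{thm:main}
Let $q\geq5$, let $\delta$ be as above, and let $I\subset(\rho-\delta,\rho)$ be a compact interval of positive length. There is $\lambda_0>0$ such that for $\lambda\leq\lambda_0$ the following holds almost surely. On $I\cup(-I)$, the spectral measure of $H$ at every vertex is equivalent to Lebesgue measure and has a square-integrable density. In particular, $I\cup(-I)$ lies in the spectrum of $H$, and the spectrum there is purely absolutely continuous.
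\end{theorem}

We do not treat the middle of the spectrum, nor tilings by other polygons. The restriction on the energy comes only from our analysis of the clean lattice; see Remark \ref{rem:range}.

Section 2 collects the geometric facts and the known theorems that we need. In Section 3 we derive the fixed point equation for $\gamma$ and solve it near $\rho$. Theorems \ref{thm:operator} and \ref{thm:main} are proved in Section 4.

\section{Walls and Green functions}

We identify $W$ with the Coxeter group
$$W=\langle s_1,\dots,s_q\mid s_i^2=(s_is_{i+1})^2=e\rangle,\qquad i\in\Z/q\Z,$$
generated by the reflections in the sides of a regular right-angled hyperbolic $q$-gon. The edges of our lattice are the pairs $\{x,xs_i\}$, and we give such an edge the label $i$. We write $|x|$ for the word length and $d$ for the graph distance. The following facts are standard \cite{Davis}.

A \emph{wall} is the fixed geodesic of a reflection in $W$. Each edge crosses exactly one wall, and $d(x,y)$ is the number of walls separating $x$ from $y$. Put $D_i:=\langle s_{i-1},s_{i+1}\rangle$. The wall crossed by $\{x,xs_i\}$ is crossed precisely by the edges $\{y,ys_i\}$ with $y\in xD_i$. The coset $xD_i$ is a geodesic path isometric to $\Z$, which we call a \emph{line}. Two walls that meet are perpendicular, and their edges have consecutive labels. If $D$ is generated by some of the $s_i$, then reduced words for elements of $D$ use only these generators, and the shortest element $x$ of a coset $xD$ satisfies $|xy|=|x|+|y|$ for all $y\in D$.

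All half-planes are congruent under automorphisms of the lattice. Moreover, each isometry of the boundary of a half-plane extends to an automorphism preserving that half-plane. For the boundary $D_i$, one uses left multiplication by $D_i$ and the automorphism $s_j\mapsto s_{2i-j}$.

We now fix
$$s:=s_1,\quad t:=s_3,\quad D_s:=\langle s_q,s_2\rangle,\quad D_t:=\langle s_2,s_4\rangle,\quad P:=\langle s_j\mid j\neq1,3\rangle.$$
The cosets $xD_s$ and $xD_t$ with $x\in P$ are called \emph{$s$-lines} and \emph{$t$-lines}. Each of the two families partitions $P$. Since $q\geq5$, we have $D_s\cap D_t=\{e,s_2\}$. For an $s$-line or $t$-line $\Lambda$, let $U_\Lambda$ be the half-plane with boundary $\Lambda s$ or $\Lambda t$, respectively. The walls with labels $1$ and $3$ are pairwise disjoint. Hence $W$ is the disjoint union of $P$ and all the $U_\Lambda$, and the only edges leaving $U_\Lambda$ are those which match its boundary with $\Lambda$. From now on, ``line'' means $s$-line or $t$-line.

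\begin{lemma}\label{lem:lines}
Let $\Lambda\neq\Lambda'$ be lines. For $x,x'\in\Lambda$ and $y,y'\in\Lambda'$ we have
$$d(x,y)+d(x',y')\geq d(x,x')-1.$$
\end{lemma}

\begin{proof}
A wall crossed by an edge of $\Lambda$ is perpendicular to the wall bounding $U_\Lambda$. Two distinct geodesics have at most one common perpendicular. So all but at most one of the walls separating $x$ from $x'$ have $\Lambda'$ entirely on one side. Each such wall separates $x$ from $y$ or $x'$ from $y'$.
\end{proof}

For real $z\geq\rho$ we put
$$g_z(x):=\sum_{n\geq0}A^n(e,x)z^{-n-1}\qquad\text{and}\qquad g:=g_\rho.$$
The group $W$ is non-elementary and word hyperbolic, so the next two theorems apply to it. The first contains Ancona's inequality at the spectral radius; see \cite{GL} for Fuchsian groups and \cite{Gouezel} for hyperbolic groups.

\begin{theorem}[Gou\"ezel-Lalley, Gou\"ezel]\label{thm:ancona}
The function $g$ is finite, and there is $C>0$ such that $g(xy)\leq Cg(x)g(y)$ whenever $|xy|=|x|+|y|$.
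\end{theorem}

\begin{theorem}[Haagerup inequality, \cite{Harpe,Jolissaint}]\label{thm:RD}
There are $C,k>0$ such that convolution by a function $f$ supported in $\{|x|\leq n\}$ has norm at most $C(1+n)^k\|f\|_2$ on $\ell^2(W)$.
\end{theorem}

We also use the strong form of the Krein-Rutman theorem \cite[Section 19]{Deimling}.

\begin{theorem}[Krein-Rutman]\label{thm:KR}
Let $K$ be a compact metric space, and let $S$ be a compact operator on $C(K)$ which maps non-zero non-negative functions to strictly positive ones. Then the spectral radius of $S$ is positive and is an algebraically simple eigenvalue. It has a strictly positive eigenfunction and a positive eigenfunctional.
\end{theorem}

The following lemma says that, on the subgroup $P$, the Green function at $\rho$ still behaves as it does away from the spectrum.

\begin{lemma}\label{lem:green}
There is $\kappa>0$ with $\sum_{x\in P}e^{2\kappa|x|}g(x)^2<\infty$. The kernel $g(x^{-1}y)$ defines a bounded operator on $\ell^2(P)$.
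\end{lemma}

\begin{proof}
Let $\rho<z\leq\rho+1$, so that $g_z\in\ell^2(W)$. Splitting paths at their first visit to $x$ gives
$$g_z(xy)\geq g_z(x)g_z(y)/g_z(e)\geq c\,g_z(x)g_z(y),$$
with $c>0$ independent of $z$. In particular, $g_z(ty)$ and $g_z(y)$ are comparable. As $W=U_{D_t}\sqcup tU_{D_t}$, it follows that $\sum_{y\in U_{D_t}}g_z(y)^2\geq c\|g_z\|_2^2$. Choose any point $x_\Lambda$ on each $t$-line $\Lambda$. The half-planes $U_\Lambda=x_\Lambda U_{D_t}$ are disjoint, so
$$\|g_z\|_2^2\geq\sum_\Lambda\sum_{y\in U_{D_t}}g_z(x_\Lambda y)^2\geq c\|g_z\|_2^2\sum_\Lambda g_z(x_\Lambda)^2.$$
Letting $z\downarrow\rho$, we get $\sum_\Lambda g(x_\Lambda)^2\leq C$.

Each $t$-line meets $D_s$ in at most two points. Hence $g$ is square summable on $D_s$, and by symmetry also on $D_t$. We now take for $x_\Lambda$ the shortest element of $\Lambda$. Theorem \ref{thm:ancona} gives
$$\sum_{x\in P}g(x)^2\leq C\sum_\Lambda g(x_\Lambda)^2\sum_{y\in D_t}g(y)^2<\infty.$$
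Thus $u_n:=\sum_{x\in P,\,|x|=n}g(x)^2$ tends to $0$. By Theorem \ref{thm:ancona} again, $u_{n+n'}\leq Cu_nu_{n'}$, so $u_n$ decays exponentially. This proves the first claim. The second follows by applying Theorem \ref{thm:RD} on each sphere.
\end{proof}

\section{Operator-valued Cauchy transforms of half-planes}

Inner products are linear in the second argument, and $\Im L:=(L-L^*)/2i$. We begin with an elementary lemma that will be used repeatedly.

\begin{lemma}\label{lem:dissipative}
Let $L$ be a bounded operator such that $M:=\Im L$ is positive and invertible. Then $L$ is invertible, $\|M^{1/2}L^{-1}M^{1/2}\|\leq1$, and
$$-\Im L^{-1}=L^{-1}M(L^{-1})^*=(L^{-1})^*ML^{-1}.$$
\end{lemma}

\begin{proof}
We have $M^{-1/2}LM^{-1/2}=T+i$ with $T$ self-adjoint, which gives the first two claims. The last one follows from $L-L^*=2iM$.
\end{proof}

Let $\B$ be the algebra of operators on $\ell^2(\Z)$ which commute with all isometries of $\Z$ and are norm limits of band operators. The Fourier transform identifies $\B$ with the even continuous functions on the circle, that is, with $C([0,\pi])$. We write $B_j:=B(0,j)=B_{-j}$ for the entries of $B\in\B$. By the symmetries of a half-plane, $\gamma(z)\in\B$ for $z\notin[-\rho,\rho]$.

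We work with the half-plane
$$U:=P\sqcup\bigsqcup_{\Lambda\neq\Lambda_0}U_\Lambda,\qquad\text{whose boundary is }\Lambda_0:=D_s,$$
and regard $J$ as the inclusion $\ell^2(\Lambda_0)\subset\ell^2(P)$. An element $B\in\B$ acts canonically on $\ell^2(\Lambda)$ for every line $\Lambda$. We denote by $B_t$ the direct sum of these copies over all $t$-lines; it acts on $\ell^2(P)$. Similarly, $B_s$ is the direct sum over all $s$-lines other than $\Lambda_0$. It acts on $\ell^2(P\setminus\Lambda_0)$ and is extended by zero. Taking the Schur complement of the half-planes $U_\Lambda$ gives
\begin{equation}\label{eq:clean}
\gamma(z)=J^*L_0(z)^{-1}J,\qquad L_0(z):=z-A_P-\gamma(z)_s-\gamma(z)_t.
\end{equation}
Here $L_0(z)^{-1}$ is the compression of $(z-A_U)^{-1}$ to $\ell^2(P)$.

Our decomposition of $U$ is invariant under $D_s$, but not under the reflection $\sigma$ of $\Lambda_0$ about $e$. We therefore put $[Z]:=\frac12(Z+\sigma Z\sigma)$ and define
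$$F(z,B):=\big[J^*(z-A_P-B_s-B_t)^{-1}J\big]$$
on the open subset of $\C\times\B$ where the inverse exists. The norm limits of finite range operators form a $C^*$-algebra, which is closed under inversion. Hence $F$ is a holomorphic map with values in $\B$. By \eqref{eq:clean}, we have the fixed point equation $\gamma(z)=F(z,\gamma(z))$. The derivative of $F(z,\cdot)$ at $\gamma(z)$ is
$$S_zB:=\big[J^*L_0(z)^{-1}(B_s+B_t)L_0(z)^{-1}J\big].$$

Now let $z\downarrow\rho$ along the real axis. The entries of $(z-A_U)^{-1}$ are non-negative, increase, and are bounded by $g(x^{-1}y)$. By Lemma \ref{lem:green}, $\gamma(z)$ converges in norm to some $\gamma_*\in\B$, and $\|L_0(z)^{-1}\|$ stays bounded. Consequently $L_0(z)$ converges in norm to a positive invertible operator $L_*$ with
\begin{equation}\label{eq:dom}
0\leq L_*^{-1}(x,y)\leq g(x^{-1}y),\qquad x,y\in P.
\end{equation}
So $F$ is holomorphic near $(\rho,\gamma_*)$, we have $F(\rho,\gamma_*)=\gamma_*$, and $S_z$ converges in norm to an operator $S_*$.

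\begin{lemma}\label{lem:perron}
The operator $S_*$ satisfies the hypotheses of Theorem \ref{thm:KR}, and its spectral radius is $1$.
\end{lemma}

\begin{proof}
(i) \emph{Compactness.} Enumerate $\Lambda_0$ as $(x_n)_{n\in\Z}$ with $x_0=e$, and put $\psi_n:=L_*^{-1}\delta_{x_n}$. We have $S_*B=[Z]$, where
$$Z(n,n')=\sum_{\Lambda\neq\Lambda_0}\langle\psi_n|_\Lambda,B\,\psi_{n'}|_\Lambda\rangle.$$
By \eqref{eq:dom} and Lemma \ref{lem:green}, $\sum_\Lambda e^{2\kappa d(x_n,\Lambda)}\|\psi_n|_\Lambda\|^2\leq C$. By Lemma \ref{lem:lines}, $d(x_n,\Lambda)+d(x_{n'},\Lambda)\geq|n-n'|-1$. The Cauchy-Schwarz inequality now gives $|Z(n,n')|\leq C\|B\|e^{-\kappa|n-n'|}$, so $S_*$ is compact.

(ii) \emph{Strict positivity.} Let $0\neq B\geq0$ and $k\in[0,\pi]$. The series $\psi:=\sum_ne^{ikn}\psi_n$ converges pointwise and boundedly. Since the rows of $L_*$ are summable, $L_*\psi=\sum_ne^{ikn}\delta_{x_n}\neq0$. Hence $\psi|_\Lambda\neq0$ for some $t$-line $\Lambda=(y_j)_{j\in\Z}$. Applying Lemma \ref{lem:lines} with the two lines in either order gives
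$$d(x_n,y_j)\geq\tfrac12(|n|+|j|)-C_\Lambda.$$
So the series for $\psi|_\Lambda$ converges absolutely in $\ell^2(\Lambda)$, and its sum decays exponentially. Its Fourier transform is then real analytic and has only finitely many zeros. Therefore $b:=\langle\psi|_\Lambda,B\,\psi|_\Lambda\rangle>0$.

Put $a_N:=\sum_{|n|\leq N}e^{ikn}\delta_{x_n}$. Since $Z$ is real and symmetric, the value of $S_*B$ at $k$ is $\lim_N\langle a_N,Za_N\rangle/2N$. Every line makes a non-negative contribution to $\langle a_N,Za_N\rangle$. The translations in $D_s$ shift $\Lambda_0$ by even distances, and by Lemma \ref{lem:lines} they move $\Lambda$ to pairwise different $t$-lines. There are $N+o(N)$ translates with a shift of at most $N-\sqrt N$, and each contributes $b+o(1)$, uniformly. Thus $(S_*B)(k)\geq b/2>0$.

(iii) \emph{The spectral radius.} Let $r$ be the spectral radius of $S_*$ and let $v$ be its strictly positive eigenfunction. For real $z>\rho$, the map $S_z$ preserves positivity, and $D:=-\gamma'(z)=J^*(z-A_U)^{-2}J$ is positive and invertible. Differentiating the fixed point equation gives
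$$D=S_zD+[J^*L_0(z)^{-2}J]\geq S_zD.$$
Hence the sequence $(S_z^nv)_n$ is bounded. On the other hand, for each $0<r'<r$ we have $S_zv\geq r'v$ if $z$ is close to $\rho$. This shows $r\leq1$.

If $r<1$, the implicit function theorem continues $\gamma$ holomorphically across $\rho$. But the entry $\gamma_0(z)=\sum_nA_U^n(e,e)z^{-n-1}$ has non-negative coefficients. Since $U$ is connected and contains arbitrarily large balls,
$$\limsup_nA_U^n(e,e)^{1/n}=\|A_U\|=\rho.$$
By Pringsheim's theorem $\gamma_0$ is singular at $\rho$, a contradiction.
\end{proof}

We can now continue $\gamma$ around the edge. The method is the one used by Lalley \cite{Lalley} for finite systems of equations on free groups. For the scalar Green function of a Fuchsian group, the square root singularity is due to Gou\"ezel and Lalley \cite{GL}. What we need is the strict positivity of the whole operator $-\Im\gamma$.

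\begin{proposition}\label{prop:regular}
There is $\delta>0$ such that for each compact interval $I\subset(\rho-\delta,\rho)$ there are $c,\eta_0>0$ with the following properties for all $z\in I+i(0,\eta_0]$:
\begin{itemize}
\item[(a)] $-\Im\gamma(z)\geq c$ and $\|\gamma(z)\|\leq1/c$;
\item[(b)] $\|B-S_zB\|\geq c\|B\|$ for all $B\in\B$;
\item[(c)] $|1+\gamma_1(z)|-|\gamma_2(z)|\geq c$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $v$ and $\nu$ be the eigenfunction and the eigenfunctional of $S_*$, with $\nu(v)=1$. We write $B=\gamma_*+\xi v+u$ with $\xi\in\C$ and $u\in\ker\nu$. The operator $1-S_*$ is invertible on $\ker\nu$. So the component of the equation $F(z,B)=B$ in $\ker\nu$ has a unique small solution $u(z,\xi)$, which is holomorphic and of order $O(|z-\rho|+|\xi|^2)$. The remaining component is $f(z,\xi):=\nu(F(z,B)-B)=0$. Expanding the resolvent, we find
$$f(z,\xi)=-\alpha_1(z-\rho)+\alpha_2\xi^2+O\big(|z-\rho|^2+|z-\rho||\xi|+|\xi|^3\big),$$
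where
$$\alpha_1=\nu\big([J^*L_*^{-2}J]\big),\qquad\alpha_2=\nu\big([J^*L_*^{-1}(v_s+v_t)L_*^{-1}(v_s+v_t)L_*^{-1}J]\big).$$
Both numbers are positive, because $L_*$ and $v_s+v_t$ are positive and invertible. Hence the zeros of $f$ near $(\rho,0)$ form a holomorphic curve $z-\rho=(\alpha_2/\alpha_1)\xi^2+O(\xi^3)$.

For real $z>\rho$ we have $\gamma(z)\leq\gamma_*$, so $\gamma(z)$ lies on the branch with $\xi<0$. By the identity theorem, $\gamma$ is near $\rho$ a holomorphic function of the principal root $\sqrt{z-\rho}$, and
$$\gamma(z)=\gamma_*-\sqrt{\alpha_1/\alpha_2}\,\sqrt{z-\rho}\;v+O(|z-\rho|).$$
In particular, $\gamma(z)$ and $S_z$ extend continuously from the upper half-plane to $(\rho-\delta,\rho)$ if $\delta$ is small. By compactness it suffices to check the three properties at each point $z=E$ of this interval.

We have $-\Im\gamma(E)=\sqrt{\alpha_1(\rho-E)/\alpha_2}\;v+O(\rho-E)$. As $v$ is strictly positive, (a) holds for small $\delta$. Next, $\partial_\xi f=2\alpha_2\xi+O(\xi^2)\neq0$ along the curve for small $\xi\neq0$. This derivative is the Schur complement of the invertible $\ker\nu$-block of $S_E-1$, which gives (b).

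For (c), let $z>\rho$ and $\psi=(z-A_U)^{-1}Ja$, and let $\psi'$ be the mirror image of $\psi$ in the wall bounding $U$. Then
$$0\leq\langle\psi+\psi',(z-A)(\psi+\psi')\rangle=2\langle a,\gamma(z)a\rangle-2\|\gamma(z)a\|^2,$$
so $\|\gamma_*\|\leq1$. The entries of $\gamma_*$ are non-negative, and their sum over $j\in\Z$ is $\|\gamma_*\|$. Thus $(\gamma_*)_1\geq0$ and $0\leq(\gamma_*)_2\leq\frac12$, and (c) follows by continuity.
\end{proof}

\section{The disordered lattice}

\subsection{Setting and first observations}

Fix $I$ and $\eta_0$ as in Proposition \ref{prop:regular}, and let $z=E+i\eta\in I+i(0,\eta_0]$. We suppress $z$ from the notation. Until Subsection 4.3 we assume that $V$ is bounded and $\lambda\leq1$. All constants $c,c_0,C,\dots$ depend only on $q$ and $I$. We put
$$X:=\Gamma-\gamma,\qquad Y:=-\Im\Gamma,\qquad y:=-\Im\gamma.$$
Since $Y\geq\eta(|z|+\|H\|)^{-2}$, the number
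$$m:=\sup\big\{\E\|Y^{-1/2}Xa\|^2\mid\langle a,ya\rangle=1\big\}$$
is finite. It measures the distance from $\Gamma$ to $\gamma$ by an operator version of the hyperbolic distance, whose use on trees goes back to \cite{FHS}. Our aim is to show $m\leq C\lambda^2$. As $H$ is real and symmetric, $X^*$ is the entrywise conjugate of $X$, and $Y$ and $y$ are real. So $m$ does not change when $X$ is replaced by $X^*$. By symmetry, $\E X\in\B$.

Let $\Gamma_\Lambda$ be the Cauchy transform of $H$ compressed to $U_\Lambda$, viewed as an operator on $\ell^2(\Lambda)$. The $\Gamma_\Lambda$ are independent copies of $\Gamma$, and they are independent of $V|_P$. We form the direct sums $\Gamma_s,\Gamma_t,X_s,X_t,Y_s,Y_t$ as before, omitting $\Lambda_0$. Inverses of operators with index $s$ are taken on $\ell^2(P\setminus\Lambda_0)$. As in \eqref{eq:clean},
$$\Gamma=J^*L^{-1}J,\qquad L:=z-H_P-\Gamma_s-\Gamma_t=L_0-V-X_s-X_t.$$
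We put $M:=\Im L=\eta+Y_s+Y_t$. For $f_s\in\ell^2(P\setminus\Lambda_0)$ and $f_t\in\ell^2(P)$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:split}
\|M^{-1/2}(f_s+f_t)\|^2\leq\|Y_s^{-1/2}f_s\|^2+\|Y_t^{-1/2}f_t\|^2.
\end{equation}
By Lemma \ref{lem:dissipative} we have $Y=J^*L^{-1}M(L^{-1})^*J$, and hence
\begin{equation}\label{eq:glue}
\|Y^{-1/2}J^*L^{-1}f\|\leq\|M^{-1/2}f\|\qquad\text{for all }f\in\ell^2(P).
\end{equation}

\begin{lemma}\label{lem:Yinverse}
If $m\leq1$, then $\|\E Y^{-1}\|\leq C$.
\end{lemma}

\begin{proof}
From $Y=y-\Im X$ we get
$$\|Y^{1/2}a\|^2\leq\|y^{1/2}a\|^2+\|Y^{1/2}a\|\,\|Y^{-1/2}Xa\|,$$
and so $\|Y^{1/2}a\|\leq\|y^{1/2}a\|+\|Y^{-1/2}Xa\|$. Since $Y^{-1/2}ya=Y^{1/2}a+Y^{-1/2}(\Im X)a$, it follows that $\E\|Y^{-1/2}ya\|^2\leq C\|a\|^2$. It remains to use $y\geq c$.
\end{proof}

For $a\in\ell^2(\Lambda_0)$ with $\langle a,ya\rangle=1$, we consider the deterministic vector $\varphi:=L_0^{-1}Ja$. It satisfies $J^*\varphi=\gamma a$. The numbers
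$$\beta_s:=\langle\varphi,y_s\varphi\rangle\qquad\text{and}\qquad\beta_t:=\langle\varphi,y_t\varphi\rangle$$
are the fluxes of this clean wave into the two families of half-planes. Since $\Im L_0\geq y_t\geq c$, we have $\|L_0^{-1}\|\leq C$ and $\|\varphi\|\leq C$.

\begin{lemma}\label{lem:flux}
We have $\beta_s+\beta_t\leq1$ and $\beta_s\geq c_0$ for some constant $c_0>0$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:dissipative} gives $1=\eta\|\varphi\|^2+\beta_s+\beta_t$. Write $\varphi=\varphi'+\varphi''$ with $\varphi'$ supported on $\Lambda_0$ and $\varphi''$ on $P\setminus\Lambda_0$. For $x\in\Lambda_0$, the vertex $xs_4$ lies in $P\setminus\Lambda_0$, and $x$ is its only neighbor in $\Lambda_0$. The $t$-line through $xs_4$ meets $\Lambda_0$ in $\{x,xs_2\}$. Hence
$$(L_0\varphi')(xs_4)=-(1+\gamma_1)\varphi(x)-\gamma_2\varphi(xs_2).$$
Since $L_0\varphi$ vanishes outside $\Lambda_0$, Proposition \ref{prop:regular}(c) gives $c\|\varphi'\|\leq\|L_0\varphi''\|\leq C\|\varphi''\|$. Thus $\|a\|=\|L_0\varphi\|\leq C\|\varphi''\|$. Finally, $\beta_s\geq c\|\varphi''\|^2$ and $\|a\|\geq c$.
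\end{proof}

\subsection{Proof of the operator-valued estimate}

We first show that $\E\Gamma$ solves the linearized clean equation up to a small error. This is our counterpart of the perturbed equation in \cite[Section 4.2]{MS}.

\begin{theorem}\label{thm:dyson}
If $m\leq1$, then
$$\E X=S_z(\E X)+\Theta\qquad\text{with}\qquad\|\Theta\|\leq C(\lambda+m).$$
In particular, $\|\E X\|\leq C(\lambda+m)$.
\end{theorem}

\begin{proof}
With $\Delta:=V+X_s+X_t$ we have $L=L_0-\Delta$, and therefore
$$X=J^*L_0^{-1}\Delta L_0^{-1}J+J^*L_0^{-1}\Delta L^{-1}\Delta L_0^{-1}J.$$
We take expectations and apply $[\,\cdot\,]$, which fixes $\E X$. The first term gives $S_z(\E X)$ plus an operator of norm at most $C\lambda$. By Lemma \ref{lem:dissipative}, the matrix element of the second term between $a'$ and $a$ has modulus at most
$$\|M^{-1/2}\Delta^*(L_0^{-1})^*Ja'\|\cdot\|M^{-1/2}\Delta L_0^{-1}Ja\|.$$
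Let $\langle a,ya\rangle=1$. By \eqref{eq:split}, Lemma \ref{lem:Yinverse} and the independence of $V|_P$ and $Y_t$,
$$\E\|M^{-1/2}\Delta\varphi\|^2\leq\E\|Y_s^{-1/2}X_s\varphi\|^2+\E\|Y_t^{-1/2}(X_t\varphi+V\varphi)\|^2\leq C(m+\lambda^2).$$
The factor containing $a'$ is bounded in the same way after complex conjugation. This gives the bound on $\Theta$. The last claim follows from Proposition \ref{prop:regular}(b).
\end{proof}

If we used only the clean wave $\varphi$ in \eqref{eq:glue}, we would get an inequality of the form $m\leq m+\text{error}$. To obtain a contraction we correct $\varphi$ by the random vector
$$w:=(\Gamma_s-\gamma_s^*)^{-1}X_s\varphi\in\ell^2(P\setminus\Lambda_0).$$
It describes the wave which the half-planes behind the $s$-lines reflect, and it depends only on $\Gamma_s$. The inverse exists because $-\Im(\Gamma_s-\gamma_s^*)=Y_s+y_s\geq c$.

\begin{lemma}\label{lem:w}
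If $m\leq1$, then $\E\|w\|^2\leq Cm$ and $\|\E w\|\leq C(\lambda+m)$.
\end{lemma}

\begin{proof}
Taking the imaginary part of $\langle w,(\Gamma_s-\gamma_s^*)w\rangle=\langle w,X_s\varphi\rangle$ gives
$$\|Y_s^{1/2}w\|^2+c\|w\|^2\leq\|Y_s^{1/2}w\|\,\|Y_s^{-1/2}X_s\varphi\|.$$
Hence $\E\|Y_s^{1/2}w\|^2\leq m$ and $c\,\E\|w\|^2\leq m$. Next, $\Gamma_s-\gamma_s^*=X_s-2iy_s$ implies
$$2iy_sw=X_sw-X_s\varphi.$$
For a deterministic unit vector $u\in\ell^2(P\setminus\Lambda_0)$ we have
$$|\E\langle u,X_sw\rangle|\leq\E\big[\|Y_s^{-1/2}X_s^*u\|\,\|Y_s^{1/2}w\|\big]\leq Cm.$$
The term $\E X_s\varphi$ is bounded by Theorem \ref{thm:dyson}, and $y_s\geq c$.
\end{proof}

\begin{proposition}\label{prop:contraction}
There is a constant $C_1$ such that, if $m\leq1$ and $0<\epsilon\leq1$,
$$m\leq(1-c_0\epsilon)m+C_1\big(\epsilon^2m+\epsilon m^{3/2}+\lambda m^{1/2}+\lambda^2\big).$$
\end{proposition}

\begin{proof}
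(i) Let $\langle a,ya\rangle=1$. We have $L\varphi=Ja-(V+X_s+X_t)\varphi$ and, by the definition of $w$,
$$Lw=(z-H_P-\gamma_s^*-\gamma_t)w-X_s\varphi-X_tw.$$
Therefore $L(\varphi-\epsilon w)=Ja-f_s-f_t$, where
\begin{gather*}
f_s:=(1-\epsilon)X_s\varphi,\qquad f_t:=X_t(\varphi-\epsilon w)+h,\\
h:=V\varphi+\epsilon(z-H_P-\gamma_s^*-\gamma_t)w.
\end{gather*}
We apply $J^*L^{-1}$ and use $J^*(\varphi-\epsilon w)=\gamma a$. This gives $Xa=J^*L^{-1}(f_s+f_t)$. By \eqref{eq:glue} and \eqref{eq:split},
\begin{equation}\label{eq:two}
\E\|Y^{-1/2}Xa\|^2\leq(1-\epsilon)^2m\beta_s+\E\|Y_t^{-1/2}f_t\|^2.
\end{equation}

(ii) On deterministic pairs $(u,u')\in\ell^2(P)\oplus\ell^2(P)$ we define a Hilbert seminorm by
$$N(u,u')^2:=\E\|Y_t^{-1/2}(X_tu+u')\|^2.$$
We have $N(\varphi,0)^2\leq m\beta_t$, and Lemma \ref{lem:Yinverse} gives $N(u,u')\leq C(\|u\|+\|u'\|)$. The random pair $\zeta:=(-\epsilon w,h)$ depends only on $\Gamma_s$ and $V|_P$, so it is independent of $\Gamma_t$. Consequently
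\begin{align*}
\E\|Y_t^{-1/2}f_t\|^2&=\E\,N\big((\varphi,0)+\zeta\big)^2\\
&\leq N(\varphi,0)^2+2N(\varphi,0)N(\E\zeta)+\E\,N(\zeta)^2.
\end{align*}
The essential point is that the mixed term involves only the mean of $\zeta$.

(iii) Since $w$ is independent of $V|_P$, Lemma \ref{lem:w} gives
$$\|\E\zeta\|\leq C(\lambda+\epsilon m)\qquad\text{and}\qquad\E\|\zeta\|^2\leq C(\lambda^2+\epsilon^2m).$$
By Lemma \ref{lem:flux}, $(1-\epsilon)^2\beta_s+\beta_t\leq1-c_0\epsilon$. We insert these bounds into \eqref{eq:two} and take the supremum over $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:operator}]
Fix $\epsilon,m_0\in(0,1]$ with $C_1\epsilon\leq c_0/4$ and $C_1\sqrt{m_0}\leq c_0/4$. If $m\leq m_0$, Proposition \ref{prop:contraction} gives $\frac12c_0\epsilon m\leq C_1(\lambda m^{1/2}+\lambda^2)$. Thus there is a constant $C_2$ such that
\begin{equation}\label{eq:gap}
m\leq m_0\quad\Longrightarrow\quad m\leq C_2\lambda^2.
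\end{equation}
Choose $\lambda_0\leq1$ with $C_2\lambda_0^2<m_0$, and let $\lambda\leq\lambda_0$. For $0\leq\theta\leq1$, let $m(\theta)$ be the value of $m$ for the potential $\theta V$. Since $\eta>0$ is fixed and $V$ is bounded, $m(\theta)$ is continuous in $\theta$, and $m(0)=0$. By \eqref{eq:gap} it takes no value in $(C_2\lambda^2,m_0]$. Hence $m(1)\leq C_2\lambda^2$. This is the second estimate of the theorem, and the first follows from Theorem \ref{thm:dyson}.
\end{proof}

\subsection{Application to the spectral measures}

Let $G(z):=\langle\delta_e,(z-H)^{-1}\delta_e\rangle$ be the scalar-valued Cauchy transform on the whole lattice. We now allow unbounded $V$. As $A$ is bounded, $H$ is self-adjoint and the finitely supported vectors form a core.

\begin{lemma}\label{lem:scalar}
For $\lambda\leq\lambda_0$ and $z\in I+i(0,\eta_0]$ we have
$$\E|G(z)|^2\leq C\qquad\text{and}\qquad\E\frac1{|\Im G(z)|}\leq C.$$
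\end{lemma}

\begin{proof}
Truncating $V$ does not increase $\lambda$, and the truncated operators converge to $H$ in the strong resolvent sense. By Fatou's lemma we may therefore assume that $V$ is bounded.

Taking the Schur complement of all the half-planes $U_\Lambda$, now including $U_{\Lambda_0}$, gives $G=\langle\delta_e,\psi\rangle$, where
$$\psi:=\tilde L^{-1}\delta_e,\qquad\tilde L:=z-H_P-\sum_\Lambda\Gamma_\Lambda.$$
Put $Y_\Lambda:=-\Im\Gamma_\Lambda$. The operator $\tilde M:=\Im\tilde L$ dominates the direct sum of the $Y_\Lambda$ over all $s$-lines, and also that over all $t$-lines. By Lemma \ref{lem:dissipative}, $|G|\leq\langle\delta_e,\tilde M^{-1}\delta_e\rangle$, and hence
$$|G|^2\leq\langle\delta_e,Y_{D_s}^{-1}\delta_e\rangle\,\langle\delta_e,Y_{D_t}^{-1}\delta_e\rangle.$$
The two factors are independent, so the first bound follows from Lemma \ref{lem:Yinverse}.

Next, $|\Im G|=\|\tilde M^{1/2}\psi\|^2$ and $1=\langle\tilde L^*\delta_e,\psi\rangle$. Therefore
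$$\frac1{|\Im G|}\leq\|\tilde M^{-1/2}\tilde L^*\delta_e\|^2,\qquad\tilde L^*\delta_e=(\bar z-H_P)\delta_e-\Gamma_{D_s}^*\delta_e-\Gamma_{D_t}^*\delta_e.$$
The vector $(\bar z-H_P)\delta_e$ is independent of $Y_t$ and has a bounded second moment, so Lemma \ref{lem:Yinverse} controls its contribution. Each of the other two terms contributes at most a constant times
$$\E\|Y^{-1/2}\Gamma^*\delta_e\|^2\leq2\,\E\|Y^{-1/2}\gamma^*\delta_e\|^2+2\,\E\|Y^{-1/2}X^*\delta_e\|^2\leq C.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Lemma \ref{lem:scalar} to a compact interval $I'\subset(\rho-\delta,\rho)$ which contains $I$ in its interior, and conclude as in \cite{Klein}. Let $\mu$ be the spectral measure of $H$ at $e$, and let $\eta_n\downarrow0$. By Fubini's theorem and Fatou's lemma, almost surely
$$\liminf_{n\to\infty}\int_{I'}|G(E+i\eta_n)|^2\,dE<\infty.$$
So the Poisson integrals $\pi^{-1}|\Im G(\cdot+i\eta_n)|$ of $\mu$ have a subsequence which converges weakly in $L^2(I')$. They also converge vaguely to $\mu$. Hence $\mu$ has a square-integrable density on $I$.

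This density equals $\pi^{-1}|\Im G(E+i0)|$ for almost every $E$. The second bound in Lemma \ref{lem:scalar} and Fatou's lemma give
$$\E\int_I|\Im G(E+i0)|^{-1}\,dE<\infty.$$
Thus the density is almost surely positive almost everywhere on $I$.

The law of $H$ is invariant under $W$, so the same holds at each of the countably many vertices. Finally, multiplication by $(-1)^{|x|}$ conjugates $A+V$ to $-(A-V)$. Applying the result to $-V$ gives the claim on $-I$.
\end{proof}

\begin{remark}\label{rem:range}
In Section 4 we used the position of $I$ only through properties (a)--(c) of Proposition \ref{prop:regular}, which concern the clean lattice alone. So extended states persist in the interior of every interval on which these properties hold. We expect this to cover the spectrum of $A$ apart from a small exceptional set, but we have not proved it.
\end{remark}

\end{document}
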